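\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\HT}{\operatorname{HT}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}

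\begin{document}
\title[A disc criterion for perfectoid towers]{Finite extensions of Tate rings and a disc criterion for perfectoid towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which $p$-adic Lie towers of finite covers of a rigid analytic space have a perfectoid limit. This happens if and only if no non-constant disc lifts to the tower, and if and only if every completed residue field is perfectoid. The inverse image of every affinoid is then affinoid perfectoid. The base may be singular, the covers may be ramified, and the Sen morphism may degenerate. As applications, we show that the minimal compactification of an arbitrary Shimura variety is perfectoid at infinite level, and that the tower attached to the cohomology of a smooth projective family is perfectoid exactly when the period map has discrete fibres.
\end{abstract}

\maketitle
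\tableofcontents

\section{Introduction}

The almost purity theorem produces new perfectoid rings from a given one, and its version for Witt-perfect rings \cite{DK15}, \cite{NS} applies to infinite integral extensions before completion. It does not tell us which infinite extensions of a Noetherian Tate ring are perfectoid to begin with. For $p$-adic Lie extensions of a local field, the answer follows from Sen's theorem \cite{Sen72}. In higher dimension the problem is posed in \cite[Question 1.1]{BCH}.

Rodr\'iguez Camargo conjectured that a $p$-adic Lie torsor over a smooth rigid space is perfectoid if and only if its geometric Sen morphism is injective on every tangent space \cite[Conjecture 3.3.5]{RC1}. He \cite{He1} deduced from this condition that the completed residue fields are perfectoid, in the case of algebraic varieties. On the other hand, Qiu and Yu \cite{QY} showed that the condition is not necessary. It also makes no sense at singular points, such as the boundary points of a minimal compactification. Our aim is to give a condition which is both necessary and sufficient, and which requires no smoothness.

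\textbf{Notation}: We fix a complete algebraically closed extension $C$ of $\Q_p$, and a compatible system of $p$-power roots of unity in $C$, with which we trivialize Tate twists. Valuations $v$ are normalized by $v(p)=1$. The word \emph{almost} refers to the basic setup $(\cO_C,\fm_C)$. Rigid spaces and diamonds are taken over $C$, and a rigid space is identified with its diamond when we form limits or cohomology. We write $\cH(x)$ for the completed residue field at a point $x$, and $\mathbb{B}^d$ for the closed unit polydisc.

A \emph{Lie tower} is a tower of finite covers which is Galois under a compact $p$-adic Lie group and is \'etale along the strata of a stratification (Definition \ref{def:tower}). Our main results are the following; see Theorem \ref{thm:main} and Theorem \ref{thm:glue}.

\begin{maintheorem}
Let $(X_n)_{n\ge0}$ be a Lie tower over a rigid space $X$, and let $Y$ be the diamond $\varprojlim X_n$. Then the following conditions are equivalent.
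\begin{itemize}
\item[$(a)$] $Y$ is representable by a perfectoid space.
\item[$(b)$] The inverse image in $Y$ of every affinoid open subset of $X$ is affinoid perfectoid.
\item[$(c)$] For every rank one point $y=(y_n)$ of $Y$, the completion $\cH(y)$ of $\varinjlim\cH(y_n)$ is a perfectoid field.
\item[$(d)$] Every morphism $\mathbb{B}^1\to X$ that lifts compatibly to all $X_n$ is constant.
\end{itemize}
\end{maintheorem}

Here is the ring-theoretic form of this statement. Call a perfectoid algebra over a Tate ring $A$ a \emph{perfectoid hull} if it is initial among such algebras. If $X$ is affinoid and the $X_n$ are reduced, then $A_\infty:=\varinjlim\cO(X_n)$, with its spectral norm, has a perfectoid hull if and only if every $C$-algebra map $A_\infty\to C\langle T\rangle$ has image $C$.

Singularities, ramification and the degeneracy locus of the Sen morphism are all handled by one gluing theorem, which has no finiteness hypothesis.

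\begin{maintheorem}
Let $(A,A^+)$ be a complete Huber pair over $(C,\cO_C)$, put $Y=\Spd(A,A^+)$, and let $g_1,\dots,g_s\in\cO(Y)$. Assume that the loci
$$
\{g_1=\cdots=g_s=0\}\quad\text{and}\quad\{|g_i|\ge r\}\qquad(1\le i\le s,\ r\in|C^\times|)
$$
are affinoid perfectoid. Then $Y$ is affinoid perfectoid.
\end{maintheorem}

We obtain the following consequences; see Corollary \ref{cor:shimura} and Corollary \ref{cor:period}.

\begin{corollary}
The following assertions hold over $\mathbb{C}_p$.
\begin{enumerate}
\item For every Shimura datum and every prime $p$, the minimal compactification at infinite level at $p$ is a perfectoid space.
\item The tower trivializing the $p$-adic cohomology of a smooth projective family over a $p$-adic variety is perfectoid if and only if the period map has discrete fibres.
\end{enumerate}
\end{corollary}

Assertion (1) is due to Scholze \cite{Sch15} for Siegel varieties and, up to the choice of compactification, for Hodge type. Hansen and Johansson \cite{HJ23} proved it for pre-abelian type, and Partofard \cite{Par} treated proper Shimura varieties at large primes. For \'etale towers over an abelian variety, the equivalence of $(a)$ and $(d)$ recovers the criterion of Bellovin, Cai and Howe \cite{BCH}.

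The paper is organized as follows.

In \S 2, we fix terminology on diamonds and towers, and recall the Sen morphism.

In \S 3, we prove the gluing theorem.

In \S 4, we establish three estimates for differentials of the residue fields at Shilov points.

In \S 5, we study finite \'etale towers over smooth affinoids. Using the trace map on differential forms of top degree, we turn the estimates of \S 4 into an almost purity statement. We also construct a disc in the tower when the Sen morphism is nowhere injective.

In \S 6, we prove Main Theorem 1 by induction on the dimension, and give the applications.

In \S 7, we record where the ideas used in the proofs come from.

Two limits of the result should be pointed out. First, it concerns the diamond $Y$. If $A_\infty^\circ$ is Witt-perfect, then the completion of $A_\infty$ is its perfectoid hull (cf.\ \cite[\S 3.2]{NS}), but in general the hull can be larger than the completion; see \cite[\S 1.1]{BCH}. Second, our proof of $(c)\Rightarrow(a)$ uses the Lie hypothesis, and we make no claim for arbitrary towers. For limits of semi-stable schemes, a valuative criterion was proved by He \cite{He2}.

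\section{Notation and preliminaries}

Our reference for diamonds is \cite{Sch17}. All sheaf cohomology is taken on the $v$-site, and $\cO$, $\cO^+$ denote the untilted structure sheaves.

\subsection{Acyclic diamonds}

\begin{definition}
We say that a diamond $Y$ is \emph{of affinoid type}, if there are a profinite group $\Pi$ and a $\Pi$-torsor $S\to Y$ with $S$ affinoid perfectoid. We say that $Y$ is \emph{acyclic}, if $H^i(Y,\cO^+/p)$ is almost zero for every $i>0$.
\end{definition}

Every $\Spd(A,A^+)$ is of affinoid type \cite[\S 15]{Sch17}. Affinoid perfectoid spaces are acyclic \cite[Proposition 8.8]{Sch17}. Hence there are almost isomorphisms
\begin{equation}\label{eq:CL}
H^i_{\mathrm{cont}}(\Pi,\cO^+(S)/p)\to H^i(Y,\cO^+/p).
\end{equation}
Let $g\in\cO(Y)$ and $r\in|C^\times|$. The subdiamonds $Y(|g|\le r)$, $Y(|g|\ge r)$ and $Y(g=0)=\varprojlim_rY(|g|\le r)$ are again of affinoid type, and they are affinoid perfectoid if $Y$ is so. Since $\cO^+(S(g=0))/p=\varinjlim_r\cO^+(S(|g|\le r))/p$, it follows from \eqref{eq:CL} that
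\begin{equation}\label{eq:cont}
\varinjlim_r H^i(Y(|g|\le r),\cO^+/p)\to H^i(Y(g=0),\cO^+/p)
\end{equation}
is an almost isomorphism.

\begin{lemma}\label{lem:recog}
The diamond $Y=\Spd(A,A^+)$ is affinoid perfectoid if and only if it is acyclic.
\end{lemma}

\begin{proof}
Assume that $Y$ is acyclic. By d\'evissage and passage to the limit, $H^1(Y,\cO^+)$ is almost zero. So $\cO^+(Y)/\varpi\to H^0(Y,\cO^+/\varpi)$ is an almost isomorphism for every nonzero $\varpi\in\fm_C$. The Frobenius map $\cO^+/p^{1/p}\to\cO^+/p$ is an isomorphism of sheaves. Therefore $\cO(Y)$ is perfectoid by \cite[Theorem 5.2]{Sch12}.

Put $Y':=\Spa(\cO(Y),\cO^+(Y))$. There are natural maps $\alpha:Y\to Y'$ and $\beta:Y'\to Y$ with $\beta\alpha=\mathrm{id}$. Since $(\alpha\beta)\alpha=\alpha$ and $\alpha^*$ is an isomorphism on global functions, $\alpha\beta$ induces the identity on $\cO(Y')$. As $Y'$ is affinoid perfectoid, $\alpha\beta=\mathrm{id}$.
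\end{proof}

This applies to the limit of any tower of affinoid rigid spaces $X_n$: take for $A^+$ the $p$-adic completion of $\varinjlim\cO(X_{n,\mathrm{red}})^\circ$, and put $A=A^+[\frac1p]$.

\subsection{Lie towers}

\begin{definition}[Lie tower]\label{def:tower}
A \emph{Lie tower} over a rigid space $X$ is a sequence of finite surjective morphisms $X=X_0\leftarrow X_1\leftarrow\cdots$ with the following properties.
\begin{enumerate}
\item A compact $p$-adic Lie group $G$ acts compatibly on the $X$-spaces $X_n$, through finite quotients, and transitively on the fibres of $X_n(C)\to X(C)$.
\item Every affinoid open subset of $X$ is a finite union of reduced Zariski locally closed subspaces $S$ such that $(X_n\times_XS)_{\mathrm{red}}\to S$ is \'etale for all $n$.
\end{enumerate}
\end{definition}

Lie towers restrict to Lie towers on open subspaces and on Zariski closed subspaces. Every $G$-torsor over $X$ is the limit of a Lie tower.

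\begin{example}\label{ex:normal}
Let $X$ be a normal algebraic variety, let $(U_n)$ be the finite levels of a $G$-torsor over a dense open subset $U$, and let $X_n$ be the normalization of $X$ in $U_n$. Then $(X_n)$ gives a Lie tower. To check (2), we may work over $\mathbb{C}$. Take a Whitney stratification for which $U$ is a union of strata. The points of $X_n$ above $x\in X$ correspond to the connected components of $U_n$ above a small neighborhood of $x$. Their number is locally constant along each stratum $S$, by Thom's isotopy lemma. So $(X_n\times_XS)_{\mathrm{red}}\to S$ is a finite open map to a smooth variety whose fibres have locally constant cardinality. Such a map is \'etale.
\end{example}

\subsection{Toric charts and the Sen morphism}\label{ss:sen}

A \emph{toric chart} of an affinoid $X$ is a morphism $X\to\Spa C\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ which is a composite of rational embeddings and finite \'etale maps. We denote by $X^{(k)}\to X$ the cover obtained by adjoining the $T_i^{1/p^k}$. The limit $X^{(\infty)}$ is a torsor under $\Gamma:=\Z_p^d$. If $Y=\varprojlim X_n$ is a tower of finite \'etale covers of $X$, we put $Y^{(\infty)}:=Y\times_XX^{(\infty)}$. By almost purity, $Y^{(\infty)}$ is affinoid perfectoid, and
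\begin{equation}\label{eq:toric}
\cO^+(Y^{(\infty)})=\Big(\varinjlim_{n,k}\cO^+(X_n^{(k)})\Big)^{\wedge}_p;
\end{equation}
see \cite[\S 4]{Sch13a}. Since $\Gamma$ has cohomological dimension $d$, the group $H^{d+1}(X,\mathcal{F})$ is almost zero for every $\cO^+$-module $\mathcal{F}$ which is finite free on $X^{(\infty)}$.

We write $(u)$ for the Kummer class of a unit $u$. The $\cO(X)$-module $H^d(X,\cO)$ is free with basis $(T_1)\cup\cdots\cup(T_d)$; see \cite[\S\S 5--6]{Sch13a}. Sending this basis to $\dlog T:=\dlog T_1\wedge\cdots\wedge\dlog T_d$, we get an isomorphism
$$
\HT:H^d(X,\cO)\to\Omega^d(X).
$$

Every compact $p$-adic Lie group embeds in some $\GL_N(\Z_p)$ \cite[\S 7.3]{DDMS}. For a closed subgroup $G\subset\GL_N(\Z_p)$ and $n\ge1$, we put $G_n:=G\cap(1+p^n\Mat_N(\Z_p))$. The map
\begin{equation}\label{eq:lambda}
\lambda:G_n\to\Mat_N(\Z/p^n),\qquad g\mapsto (g-1)/p^n
\end{equation}
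is a homomorphism, and the kernel of $\lambda\bmod p^j$ is $G_{n+j}$ for $j\le n$.

We use the following form of geometric Sen theory. See \cite{Fa05}, \cite{Pan22}, \cite[Theorems 3.3.2 and 3.3.4]{RC1}, and \cite[Appendix A]{DLLZ} for the decompletion.

\begin{theorem}\label{thm:sen}
Let $X$ be smooth, let $G\subset\GL_N(\Z_p)$ be closed, and let $Y\to X$ be a $G$-torsor. There is an $\cO$-linear map $\theta:T_X\otimes\cO\to\Mat_N(\cO)$ on $Y$, called the \emph{Sen morphism}, with the following properties.
\begin{enumerate}
\item It is compatible with pullback along morphisms of smooth rigid spaces, and it vanishes for a trivial torsor.
\item Assume that $X$ has a toric chart, and put $\theta_i:=\theta(T_i\partial/\partial T_i)$. After replacing $X$ by a rational neighborhood of any given point, there exist $m\ge0$, commuting matrices $\theta'_i\in\Mat_N(\cO(X^{(m)}))$, and $M\in\GL_N(\cO(Y^{(\infty)}))$ such that $\theta_i=M\theta'_iM^{-1}$ and
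$$
g\cdot\sigma(M)=M\exp\Big(\sum_i\gamma_i\theta_i'\Big)\qquad\text{for all }\sigma=(g,\gamma)\in G\times p^m\Gamma.
$$
\end{enumerate}
\end{theorem}

In (2), the points of $X$ where $\theta$ is not injective form the image of a Zariski closed subset of $X^{(m)}$. Hence the degeneracy locus of $\theta$ is always Zariski closed in $X$.

\section{Gluing along Zariski closed subsets}

Main Theorem 2 follows from Lemma \ref{lem:recog} and the next result.

\begin{theorem}\label{thm:glue}
Let $Y$ be a diamond of affinoid type and let $g_1,\dots,g_s\in\cO(Y)$. Assume that $Y(g_1=\cdots=g_s=0)$ is acyclic, and that $Y(|g_i|\ge r)$ is affinoid perfectoid for all $i$ and all $r\in|C^\times|$. Then $Y$ is acyclic.
\end{theorem}

\begin{proof}
The hypotheses pass to $Y(g_1=0)$ with the functions $g_2,\dots,g_s$. By induction, it therefore suffices to treat a single function $g$, and we may assume that $g\in\cO^+(Y)$. Put $U_r:=Y(|g|\le r)$ and $Y_r:=Y(|g|\ge r)$. Fix $i>0$, a class $c_0\in H^i(Y,\cO^+/p)$ and a nonzero element $\varpi\in\fm_C$. We shall show that $\varpi^4c_0=0$.

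By \eqref{eq:cont}, the class $c:=\varpi^2c_0$ vanishes on $U_r$ for some $r<1$. Choose first $\alpha\in\Z[\frac1p]_{>0}$ and then $r'\in|C^\times|$ with $r'<r$ so that
\begin{equation}\label{eq:radii}
r^\alpha\ge|\varpi|,\qquad (r'/r)^\alpha\le|p|.
\end{equation}
The class $c$ also vanishes on $Y_{r'}$. Put $W:=U_r\cap Y_{r'}$. The Mayer--Vietoris sequence for $Y=U_r\cup Y_{r'}$ shows that $c$ is the boundary of some $f\in H^{i-1}(W,\cO^+/p)$. Since $W$ is affinoid perfectoid, we have $\varpi c=0$ if $i>1$.

Suppose that $i=1$, and write $Y_{r'}=\Spa(R,R^+)$. As $g$ is a unit in $R$, the approximation lemma \cite[Corollary 6.7]{Sch12} gives $h\in R^\flat$ with $|h^\sharp|=|g|$ on $Y_{r'}$. Choose $\rho\in C^\flat$ with $|\rho^\sharp|=r$, and put $z:=(h/\rho)^\sharp$. This element comes with $p$-power roots, and $W=Y_{r'}(|z|\le1)$. By \cite[Lemma 6.4]{Sch12}, $\varpi f$ is represented by a finite sum
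$$
\sum_\beta a_\beta z^\beta\qquad(a_\beta\in R^+,\ \beta\in\Z[\tfrac1p]_{\ge0}).
$$
Let $f_1$ be the sum of the terms with $\beta<\alpha$. On $Y_{r'}$ we have $|z|\le r^{-1}$, so $\varpi f_1\in R^+$ by \eqref{eq:radii}. On $U_{r'}\cap Y_{r'}$ we have $|z|=r'/r$, so the remaining terms are divisible by $p$ there. Thus the restriction of $\varpi^2f$ to $U_{r'}\cap Y_{r'}$ extends to $Y_{r'}$. Its boundary for the covering $Y=U_{r'}\cup Y_{r'}$ is $\varpi^2c$. Hence $\varpi^2c=0$, as desired.
\end{proof}

\section{Differentials of divisorial fields}

\subsection{The lattice of integral forms}\label{ss:lattice}

We call $K$ a \emph{divisorial field} of dimension $d$, if it is a finite extension of the completion of $C(T_1,\dots,T_d)$ for the Gauss norm. If $x$ is a Shilov point of a smooth affinoid of pure dimension $d$, then $\cH(x)$ is such a field, by Noether normalization.

A divisorial field is stable \cite[\S 5.3.2]{BGR84} and satisfies $|K|=|C|$. It is the completion of a function field $F$ over $C$. Choose $t_1,\dots,t_d\in F$ lifting a separating transcendence basis of the residue field. By stability, $K$ is unramified over the completion of $C(t_1,\dots,t_d)$. Hence the $p$-adic completion $\Omega_K^+$ of $\Omega_{\cO_K/\cO_C}$ is free with basis $\dlog t_1,\dots,\dlog t_d$. Put $\Omega_K:=\Omega_K^+[\frac1p]$.

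For $\omega\in\bigwedge^d\Omega_K$, let $v_K(\omega)$ be the valuation of $\omega$ with respect to the lattice $\bigwedge^d\Omega_K^+$. For $u=(u_1,\dots,u_d)\in(\cO_K^\times)^d$, we put
$$
\dlog u:=\dlog u_1\wedge\cdots\wedge\dlog u_d,\qquad\delta(K,u):=v_K(\dlog u)\in[0,\infty].
$$
If $L/K$ is finite, then $\Omega_K^+\subset\Omega_L^+$ and $\Omega_L^+/\cO_L\Omega_K^+=\Omega_{\cO_L/\cO_K}$. The Fitting ideal of this module is the different $\mathfrak{d}_{L/K}$ \cite[\S 6.3]{GR03}. Therefore
\begin{equation}\label{eq:diff}
v_L(\omega)=v_K(\omega)+v(\mathfrak{d}_{L/K})\ge v_K(\omega).
\end{equation}

We abbreviate $H^q(\Spd(K,\cO_K),-)$ to $H^q(K,-)$. The following fact is standard.

\begin{lemma}\label{lem:HT}
There is an isomorphism of graded $K$-algebras $\HT:H^*(K,\cO)\to\bigwedge^*\Omega_K$ which sends $(u)$ to $\dlog u$ for all $u\in K^\times$. It maps the image of $H^q(K,\cO^+)$ into $\bigwedge^q\Omega_K^+$.
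\end{lemma}

\begin{proof}
The completion of $K(t_1^{1/p^\infty},\dots,t_d^{1/p^\infty})$ is perfectoid. Its valuation ring is the completed direct sum of the $\cO_Kt^a$ for $a\in(\Z[\frac1p]\cap[0,1))^d$. Taking $\Z_p^d$-cohomology, we see that $H^*(K,\cO^+)$ is almost the sum of the exterior algebra over $\cO_K$ on the classes $(t_i)$ and a module killed by $p$. Define $\HT$ by $(t_i)\mapsto\dlog t_i$. The formula for $u\in F^\times$ follows from \cite[Proposition 3.23 and Lemma 3.24]{Sch13b}, applied to a smooth model of $F$. It extends to $K^\times$ by density.
\end{proof}

In particular, the map $\HT$ of \S\ref{ss:sen} is compatible with restriction to Shilov points.

\subsection{Kummer extensions}

We first bound the ramification of an abelian extension from above. The bound does not depend on the number of generators.

\begin{lemma}\label{lem:upper}
Let $L/K$ be a finite abelian extension of divisorial fields whose group is killed by $p^k$. Then $p^{k+2}\Omega_L^+\subset\cO_L\Omega_K^+$.
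\end{lemma}

\begin{proof}
Taylor expansion gives a $C$-algebra map $\varphi:K\to L\langle z_1,\dots,z_d\rangle$ with $\varphi(t_i)=t_i(1+p^{k+2}z_i)$, such that $\varphi(a)-a\in p^{k+2}(z_1,\dots,z_d)\cO_L\langle z\rangle$ for $a\in\cO_K$. So for $u\in\cO_K^\times$, the element $\varphi(u)/u$ has a $p^k$-th root with constant term $1$. Since $L$ is generated by $p^k$-th roots of such units, $\varphi$ extends to a map $L\to L\langle z\rangle$ whose constant term is the identity. By integrality, it carries $\cO_L$ into $\cO_L\langle z\rangle$. The coefficient of $z_i$ is the derivation $p^{k+2}t_i\partial/\partial t_i$, which therefore preserves $\cO_L$.
\end{proof}

The next lemma is a version of an estimate of Faltings \cite{Fa88}.

\begin{lemma}\label{lem:faltings}
Let $u\in(\cO_K^\times)^d$ and assume that $\delta:=\delta(K,u)$ is finite. Put $u':=u^{1/p}$, $L:=K(u')$ and $\delta':=\delta(L,u')$. Then
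$$
\delta'\le\delta-\frac{\min(1,\delta)}{d+1}.
$$
\end{lemma}

\begin{proof}
Put $\eta:=\delta-\delta'$. Since $\dlog u=p^d\dlog u'$, \eqref{eq:diff} gives $v(\mathfrak{d}_{L/K})=d-\eta$. The algebra $E:=K[z_1,\dots,z_d]/(z_i^p-u_i)$ is a product of copies of $L$. So the trace of every element of $E^\circ$ has valuation at least $d-\eta$. If $e=\sum_ae_az^a\in E^\circ$ with $0\le a_i<p$, then $e_a=p^{-d}\Tr(ez^{-a})$ satisfies $v(e_a)\ge-\eta$. Thus $\eta\ge0$, and an element $\pi\in C$ of valuation $\eta$ satisfies $\pi\cO_L\subset\cO_K[u']$.

Let $\Lambda\subset\Omega_L^+$ be the span of the $\dlog u_i'$, and put $P:=\cO_L\Omega_K^+$. We have shown that $\pi\Omega_L^+\subset P+\Lambda$. Measure the length of a finitely presented torsion module by the valuation of its Fitting ideal. Then $\Omega_L^+/(P+\Lambda)$ has length at most $d\eta$. The module $Q:=P/p\Lambda$ has length $\delta$, and $(P+\Lambda)/\Lambda\cong Q/Q[p]$ has length at most $\delta-\min(1,\delta)$. Adding these lengths gives $\delta'\le d\eta+\delta-\min(1,\delta)$, that is, $(d+1)\eta\ge\min(1,\delta)$.
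\end{proof}

Finally, we show that the Sen morphism approximates the logarithmic derivatives of Kummer generators. Let $\overline{K}$ denote a completed algebraic closure of $K$, and let $\Gal_K$ be the absolute Galois group.

\begin{lemma}\label{lem:approx}
For every $b\ge0$ there is an integer $c>0$ with the following property. Let $K$ be a divisorial field, let $n\ge c$, and let $\rho:\Gal_K\to1+p^n\Mat_N(\Z_p)$ be a continuous homomorphism. Let $w_1,\dots,w_d\in\cO_K^\times$ have Kummer cocycles $\tau_i:\Gal_K\to\Z_p$. Let $M\in\GL_N(\overline K)$ and $\theta_i'\in\Mat_N(K)$. Assume that the entries of $M$, $M^{-1}$ and $\theta_i'$ have valuation at least $-b$, and that
$$
\rho(\sigma)\sigma(M)=M\exp\Big(p^n\sum_i\tau_i(\sigma)\theta_i'\Big)\qquad(\sigma\in\Gal_K).
$$
Let $\ell$ be a matrix entry, viewed as a linear form. If the Kummer cocycle of $u\in K^\times$ is congruent to $\ell\circ\lambda\circ\rho$ modulo $p^n$, then
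$$
\dlog u\equiv\sum_i\ell(M\theta_i'M^{-1})\dlog w_i\pmod{p^{n-c}\cO_{\overline K}\Omega_K^+}.
$$
\end{lemma}

\begin{proof}
Write $O(p^k)$ for a matrix whose valuation is at least $k$ minus a constant depending only on $b$. We have $\sigma(M)-M=O(p^n)$. By the Ax--Sen--Tate theorem \cite{Ax70}, whose constant does not depend on $K$, we can write $M=M_0+p^nB$ with $M_0\in\Mat_N(K)$ and $B=O(1)$. For $n$ large, $M_0$ is invertible and $M_0^{-1}=M^{-1}+O(p^n)$. Put $A_i:=M_0\theta_i'M_0^{-1}\in\Mat_N(K)$. Expanding the given equation up to $O(p^{2n})$ and dividing by $p^n$, we obtain
$$
\frac{\rho(\sigma)-1}{p^n}=\sum_i\tau_i(\sigma)A_i-(\sigma-1)(BM_0^{-1})+O(p^n).
$$
Hence, for some $c_1$ depending only on $b$, the class $p^{c_1}(u)-\sum_ip^{c_1}\ell(A_i)(w_i)$ lies in $p^nH^1(K,\cO^+)$. Now apply Lemma \ref{lem:HT}, and note that $A_i=M\theta_i'M^{-1}+O(p^n)$.
\end{proof}

\section{Finite \'etale towers}

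In this section, $X$ is smooth of pure dimension $d\ge1$, and $Y\to X$ is a torsor under a closed subgroup $G\subset\GL_N(\Z_p)$. We put $X_n:=Y/G_n$.

\subsection{Trace maps and the Sen morphism}

\begin{theorem}\label{thm:etale}
Assume that $X$ is an affinoid with a toric chart, and that $\theta$ is injective at every point. Then $Y$ is affinoid perfectoid.
\end{theorem}

By a \emph{minor} of $\theta$, we mean a function $\det(\ell_a(\theta_i))_{a,i}\in\cO(Y)$, where $\ell_1,\dots,\ell_d$ are matrix entries. We first treat the case where one minor works everywhere.

\begin{proposition}\label{prop:trace}
Assume that $X$ is an affinoid with a toric chart, and that some minor $J=\det(\ell_a(\theta_i))$ is a unit in $\cO(Y)$. Then the following assertions hold.
\begin{enumerate}
\item For every $k\ge0$ and every nonzero $\varpi\in\fm_C$, the image of the trace map $\cO^+(X_n^{(k)})\to\cO^+(X_n)$ contains $\varpi^3$ for $n\gg0$.
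\item $Y$ is affinoid perfectoid.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Put $\varepsilon:=v(\varpi)$. Let $n\ge k$ be large, and put $j:=\lfloor n/2\rfloor$. Consider the characters $\chi_a:=\ell_a\circ\lambda:G_n\to\Z/p^n$ given by \eqref{eq:lambda}. Let $G'\subset G_n$ be the common kernel of the $\chi_a\bmod p^j$, and put
$$
X':=Y/G',\qquad Z':=X'\times_XX^{(k)}.
$$
Since $G_{n+j}\subset G'$, it suffices to find an element of $\cO^+(Z')$ whose trace to $\cO^+(X')$ is $\varpi^3$.

By a \emph{test point}, we mean a point $y\in Y^{(\infty)}(\overline K)$ above a Shilov point $x$ of $X$, where $K=\cH(x)$. The Shilov boundary of a finite \'etale cover is the inverse image of the Shilov boundary. So \eqref{eq:toric} shows that the spectral norm of $\cO(Y^{(\infty)})$ is the supremum over the test points. Given $y$, let
$$
K_n,\quad F_n,\quad L_n,\quad K',\quad F'\ \subset\overline K
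$$
be the completed residue fields of its images in $X_n$, $X_n^{(k)}$, $X_n^{(n)}$, $X'$, $Z'$, respectively. There are only finitely many $x$, and all implied constants below are independent of $n$ and $y$.

\emph{Step 1: the ramification of $L_n$.} The extension $L_n/L_{\lceil n/2\rceil}$ is abelian, with group killed by $p^{\lfloor n/2\rfloor}$. Applying Lemma \ref{lem:upper} along the chain $n,\lceil n/2\rceil,\dots,1$, we find
$$
p^{n+2\lceil\log_2n\rceil}\Omega_{L_n}^+\subset\cO_{L_n}\Omega_{L_1}^+.
$$
Put $w_i:=T_i^{1/p^n}\in L_n$. Then $\dlog w=p^{-dn}\dlog T$, and therefore $\delta(L_n,w)=O(\log n)$.

\emph{Step 2: Kummer generators.} Choose $u_a\in\cO_{K_n}^\times$ whose Kummer cocycle modulo $p^n$ is the character induced by $\chi_a$. Apply Theorem \ref{thm:sen}(2) near each $x$. The resulting matrices are bounded, so for $n$ large Lemma \ref{lem:approx} applies to $L_n$ with a fixed $b$. It gives
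$$
\dlog u_a\equiv\sum_i\ell_a(\theta_i)(y)\dlog w_i\pmod{p^{n-c}\cO_{\overline K}\Omega_{L_n}^+}.
$$
Hence $\dlog u-J(y)\dlog w$ has valuation at least $n-O(1)$ with respect to $L_n$. On the other hand, $J(y)\dlog w$ has valuation $O(\log n)$, by Step 1 and because $J$ is a unit. Write $\omega\approx\omega'$ if $\omega\in(1+p\cO_{\overline K})\omega'$. For $n$ large, we conclude that
\begin{equation}\label{eq:u}
\dlog u\approx p^{-dn}J(y)\dlog T,\qquad\delta(F_n,u)\le\delta(L_n,u)=O(\log n).
\end{equation}
Put $u':=u^{1/p^j}$. Then $K'=K_n(u')$ and $F'=F_n(u')$. Apply Lemma \ref{lem:faltings} $j$ times, starting from $F_n$. Since $j$ grows linearly in $n$, we get, for $n$ large,
\begin{equation}\label{eq:small}
\delta(F',u')\le\varepsilon.
\end{equation}

\emph{Step 3: a nowhere vanishing form.} The characters $\chi_a/p^j:G'\to\Z/p^{n-j}$ define classes in $H^1(X',\cO^+/p^{n-j})$. Let $\kappa$ be their cup product. As $H^{d+1}(X',\cO^+)$ is almost zero, $\varpi\kappa$ lifts to a class $\widetilde\kappa\in H^d(X',\cO^+)$. Put $\omega:=\HT(\widetilde\kappa)\in\Omega^d(X')$.

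Over $K'$, the character $\chi_a/p^j$ is the Kummer cocycle of $u_a'$ modulo $p^{n-j}$. So Lemma \ref{lem:HT} gives $v_{K'}(\omega-\varpi\dlog u')\ge n-j$. For $n$ large, \eqref{eq:diff}, \eqref{eq:u} and \eqref{eq:small} now imply
\begin{equation}\label{eq:omega}
\omega\approx\varpi\dlog u'\approx\varpi p^{-d(n+j)}J(y)\dlog T,\qquad v_{F'}(\omega)\le2\varepsilon.
\end{equation}
Thus the function $\omega/(\varpi p^{-d(n+j)}J\dlog T)$ on $Y^{(\infty)}$ is congruent to $1$ modulo $p$ at every test point, and hence everywhere. It follows that $\omega$ has no zeros on $X'$.

\emph{Step 4: the trace.} Let $\pi:Z'\to X'$ be the projection. The trace $\pi_*\cO^+\to\cO^+$ is a surjection of sheaves. Its kernel is finite free on $X'^{(\infty)}$, over which $\pi$ splits. So $H^d(Z',\cO^+)\to H^d(X',\cO^+)$ is almost surjective. Take a preimage of $\varpi\widetilde\kappa$, and let $\eta\in\Omega^d(Z')$ be its image under $\HT$. The projection formula gives $\Tr(\eta)=\varpi\omega$, and Lemma \ref{lem:HT} gives $v_{F'}(\eta)\ge0$ at every test point.

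By Step 3, $e:=\varpi^2\eta/\omega$ is a function on $Z'$, and $\Tr(e)=\varpi^3$. By \eqref{eq:omega}, we have $|e|\le1$ at all Shilov points of $Z'$. Hence $e\in\cO^+(Z')$, as desired.

(2): Put $N_k:=\varinjlim_n\cO^+(X_n^{(k)})/p$. By \eqref{eq:CL} and \eqref{eq:toric}, $H^i(Y,\cO^+/p)$ is almost isomorphic to $\varinjlim_kH^i(\Gamma/p^k\Gamma,N_k)$. When a finite group acts on a ring, the trace of any element kills the higher cohomology of that ring. So (1) shows that $Y$ is acyclic, and Lemma \ref{lem:recog} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:etale}]
The minors of $\theta$ have no common zero. By Theorem \ref{thm:glue} and Lemma \ref{lem:recog}, it suffices to show that $Y(|J|\ge r)$ is affinoid perfectoid for every minor $J$ and every $r\in|C^\times|$.

By \eqref{eq:toric}, there is some $f\in\cO(X_n^{(k)})$ such that $f-J$ has spectral norm less than $r$. Since $J$ is $\Gamma$-invariant, the same holds for every $\Gamma$-conjugate of $f$. So at a given point, either $|J|$ and the absolute values of all these conjugates are at least $r$, or they are all less than $r$. Let $h\in\cO(X_n)$ be the norm of $f$. Then $Y(|J|\ge r)$ is the inverse image of the rational subset $\{|h|\ge r^{p^{kd}}\}$ of $X_n$. This subset has a toric chart, and Proposition \ref{prop:trace} applies to the $G_n$-torsor over it.
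\end{proof}

\subsection{Discs in a degenerate tower}

\begin{proposition}\label{prop:disc}
Assume that $X\ne\emptyset$ and that $\theta$ is nowhere injective. Then some non-constant morphism $\mathbb{B}^1\to X$ lifts to $Y$.
\end{proposition}

\begin{proof}
Apply Theorem \ref{thm:sen}(2) near a classical point, and shrink $X$ to a polydisc over which $X^{(m)}$ splits. Then the $\theta_i'$ become matrices of analytic functions on $X$, and they are linearly dependent at every point. Hence there is a nonzero analytic vector field $\xi$ with $\theta(\xi)=0$. Take an integral curve of $\xi$ through a point where $\xi\ne0$. By Theorem \ref{thm:sen}(1), we are reduced to the following claim: if $X$ is a disc and $\theta=0$, then $Y$ is trivial over a smaller disc.

After shrinking $X$, Theorem \ref{thm:sen}(2) gives $M\in\GL_N(\cO(Y))$ with $g\cdot g(M)=M$ for all $g\in G$. Choose $b$ such that the entries of $M^{\pm1}$ have valuation at least $-b$ on $Y$, and let $c$ be as in Lemma \ref{lem:approx}.

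Suppose that $X_n\to X$ has a section over a closed disc $D$ centered at $0$, with coordinate $t$ of norm $1$. The section reduces $Y|_D$ to a $G_n$-torsor. Each entry of $\lambda$ then defines a $\mu_{p^n}$-torsor on $D$, which is given by a unit $u$ with $u(0)=1$. Write $\dlog u=\sum_{i\ge1}a_it^i\dlog t$. For $n\ge c$, Lemma \ref{lem:approx} at the Gauss point of $D$ gives $v(a_i)\ge n-c$. On the disc $D':=\{v(t)\ge1/n\}$, the series $\log u=\sum a_it^i/i$ therefore has valuation at least
$$
n-c+\min_{i\ge1}\big(i/n-v(i)\big)\ge n-O(\log n).
$$
If $n\ge n_0$, where $n_0$ depends only on $c$, this is at least $\lceil n/2\rceil+2$. Then $u$ has a $p^{\lceil n/2\rceil}$-th root on $D'$. As this holds for every entry, the section lifts to $X_{n+\lceil n/2\rceil}$ over $D'$.

The cover $X_{n_0}$ has a section over some disc centered at $0$. Iterate the above construction with $n_{i+1}:=n_i+\lceil n_i/2\rceil$. Since $\sum1/n_i<\infty$, all the resulting sections are defined on one disc of positive radius. This proves the claim.
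\end{proof}

\section{The disc criterion}

\subsection{Proof of the criterion}

\begin{theorem}\label{thm:main}
For every Lie tower, the conditions $(a)$, $(b)$, $(c)$ and $(d)$ of Main Theorem 1 are equivalent.
\end{theorem}

\begin{proof}
$(b)\Rightarrow(a)$ is clear.

$(a)\Rightarrow(c)$: Let $F$ be the completed residue field at $y$ of the perfectoid space representing $Y$. Both $\Spd(F,\cO_F)$ and $\Spd(\cH(y),\cO_{\cH(y)})$ are the subsheaf of $Y$ consisting of the maps with image in $\{y\}$. Taking global functions and using the Ax--Sen--Tate theorem, we get $\cH(y)=F$, which is perfectoid.

$(c)\Rightarrow(d)$: Let $f:\mathbb{B}^1\to X$ lift to $Y$, and let $y\in Y$ be the image of the Gauss point $\zeta$. Then $\cH(y)\subset\cH(\zeta)$. The derivation $\partial=d/dT$ of $\cH(\zeta)$ is bounded. Let $s$ be the supremum of $|\partial a|$ for $a\in\cO_{\cH(y)}$. Every such $a$ has the form $a_1^p+pa_2$ with $a_1,a_2\in\cO_{\cH(y)}$. So $s\le|p|s$, and hence $s=0$. Thus every function defined near $f(\zeta)$ pulls back to a function which is constant near $\zeta$. Therefore $f$ is constant.

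$(d)\Rightarrow(b)$: We may assume that $X$ is a reduced affinoid. We argue by induction on $d=\dim X$. If $d=0$, then $Y$ is the product of $\Spd C$ with a profinite set, which is affinoid perfectoid. Let $d\ge1$. Condition $(d)$ passes to subspaces. So Main Theorem 2 and the induction hypothesis allow the following reduction.
\begin{itemize}
\item[$(*)$] If the zero locus of $g\in\cO(X)$ has dimension less than $d$, then we may replace $X$ by the connected components of $\{|g|\ge r\}$ for $r\in|C^\times|$.
\end{itemize}

Take a Noether normalization $X\to\mathbb{B}^d$. By generic \'etaleness and Definition \ref{def:tower}(2), there is a nonzero $g\in\cO(\mathbb{B}^d)$ such that all the maps $X_{n,\mathrm{red}}\to X\to\mathbb{B}^d$ are \'etale over $\{g\ne0\}$. Moreover, $\mathbb{B}^d$ is isomorphic to the rational subset $\{|T_i-1|\le|p|\}$ of the torus. By $(*)$, we may therefore assume that $X$ is connected with a toric chart, and that the $X_n$ are \'etale over $X$.

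The fibre $\Phi$ of $Y$ over a classical point is a homogeneous $G$-set $G/I$. The fundamental group of $X$ acts on $\Phi$ by $G$-automorphisms. So it acts through a closed subgroup $H$ of $N_G(I)/I$, and the action of $H$ is free. The group $H$ is a compact $p$-adic Lie group. A continuous section of $\Phi\to\Phi/H$ gives an isomorphism $Y\cong(\Phi/H)\times Y^0$, where $Y^0\to X$ is an $H$-torsor. Replacing $Y$ by $Y^0$, we may assume that we are in the situation of \S 5.

By $(d)$ and Proposition \ref{prop:disc}, the degeneracy locus of $\theta$ is a proper Zariski closed subset of $X$. Choose a nonzero function vanishing on it, and apply $(*)$ again. Now $\theta$ is injective everywhere, and Theorem \ref{thm:etale} completes the proof.
\end{proof}

\subsection{Applications}

In this subsection, we take $C=\mathbb{C}_p$. We use two simple facts. First, after shrinking, a non-constant disc in a stratified variety lies in one stratum. Second, if the Sen morphism of a torsor over a smooth space is everywhere injective, then no non-constant disc lifts to it, by Theorem \ref{thm:sen}(1).

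\begin{corollary}\label{cor:shimura}
Let $(\mathbf{G},\mathfrak{X})$ be a Shimura datum and let $K=K^pK_p$ be a neat level. Let $K_{p,n}$ be a decreasing sequence of open normal subgroups of $K_{p,0}=K_p$ with trivial intersection. Let $X$ be either the minimal compactification of $\Sh_K$, or a smooth projective toroidal compactification with normal crossings boundary. Let $X_n$ be the normalization of $X$ in $\Sh_{K^pK_{p,n}}$. Then $\varprojlim X_n$ is a perfectoid space, and it is affinoid perfectoid over every affinoid open subset of $X$.
\end{corollary}

\begin{proof}
The $X_n$ form a Lie tower by Example \ref{ex:normal}. In the toroidal case, condition $(c)$ is the stalkwise perfectoidness theorem of He \cite{He1}.

In the minimal case, $X_n$ is the minimal compactification at level $K^pK_{p,n}$, and we check $(d)$. Identify $C$ with $\mathbb{C}$ as an abstract field. Suppose that a non-constant disc lifts. After shrinking it, its lifts lie in a compatible system of connected strata $S_n\subset X_n$, possibly the open ones. The group $K_p$ permutes transitively the compatible systems above $S_0$. So the description of the strata in \cite[Chapters 4 and 6]{Pi90} gives
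$$
S_n(\mathbb{C})=\Delta_n\backslash F,\qquad\Delta_n\subset\mathbf{Q}(\Q)\cap gK^pK_{p,n}g^{-1},
$$
where the rational boundary component $F$, its parabolic subgroup $\mathbf{Q}$, and $g\in\mathbf{G}(\mathbb{A}_f)$ do not depend on $n$. Here $F$ is a connected component of an adjoint Shimura datum $(\mathbf{G}',\mathfrak{X}')$, and $\Delta_n$ acts through a homomorphism $\varphi:\mathbf{Q}\to\mathbf{G}'$ defined over $\Q$.

Choose a neat level $K'^pK_p'$ for $\mathbf{G}'$ such that $K'^p$ contains the image of $\Delta_0$. For every open subgroup $K_p''\subset K_p'$, we have $\varphi(\Delta_n)\subset K'^pK_p''$ for $n\gg0$. This gives compatible finite \'etale maps $S_n\to\Sh_{K'^pK_p''}(\mathbf{G}',\mathfrak{X}')$, which are algebraic by Borel's theorem. Hence a non-constant disc lifts to the $K_p'$-torsor over $\Sh_{K'^pK_p'}(\mathbf{G}',\mathfrak{X}')$. But the Sen morphism of this torsor is everywhere injective, by the computation of Rodr\'iguez Camargo \cite{RC2}. This is a contradiction.
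\end{proof}

The next statement assumes neither smoothness of the base nor an infinitesimal Torelli theorem.

\begin{corollary}\label{cor:period}
Let $E\subset C$ be a finite extension of $\Q_p$, and fix an embedding $E\to\mathbb{C}$. Let $S$ be a variety over $E$, let $f:\mathcal{X}\to S$ be smooth and projective, and let $q\ge0$. Let $Y\to S_C$ be the torsor of bases of $R^qf_*\Z_p$ modulo torsion. Then the following conditions are equivalent.
\begin{itemize}
\item[$(a)$] $Y$ is a perfectoid space.
\item[$(b)$] The local period maps of $R^qf_*\mathbb{C}$ on $S(\mathbb{C})$ have discrete fibres.
\end{itemize}
\end{corollary}

\begin{proof}
By Noetherian induction, choose a finite stratification of $S$ by smooth subvarieties $S'$ such that the Kodaira--Spencer map $T_{S'}\to\mathcal{E}nd(\operatorname{gr}H^q_{\mathrm{dR}})$ has constant rank on each of them. Over $\mathbb{C}$, this map is the differential of the period map of $S'$. So $(b)$ holds if and only if it is injective on every stratum.

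On $S'$, the local system is de Rham \cite[Theorem 8.8]{Sch13a}. Hence its Sen morphism is identified, up to sign, with the Kodaira--Spencer map; see \cite{LZ17} and \cite{RC1}. If this map is injective on every stratum, then no non-constant disc lifts to $Y$. Otherwise, one does by Proposition \ref{prop:disc}. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Appendix: Historical remarks on criteria for perfectoidness}

The study of traces in infinitely ramified towers begins with Tate \cite{Ta67}. Sen \cite{Sen72} analyzed $p$-adic Lie extensions of local fields through their abelian subquotients, as we do with $G_n/G_{2n}$. Coates and Greenberg \cite{CG96} characterized deep ramification by the almost surjectivity of traces, and Proposition \ref{prop:trace}(1) is a statement of this kind. The method of measuring ramification by differentials, and the proof of Lemma \ref{lem:faltings}, come from Faltings \cite{Fa88}.

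The link between the geometric Sen morphism and perfectoidness emerged from the work of Pan \cite{Pan22} and Rodr\'iguez Camargo \cite{RC1}, \cite{RC2}. He \cite{He1} related it to the differentials of valuation rings. In the opposite direction, Qiu and Yu \cite{QY} proved that a perfectoid torsor over a smooth curve has a generically injective Sen morphism. Proposition \ref{prop:disc} and Theorem \ref{thm:main} give this in every dimension.

The proof of Theorem \ref{thm:glue} adapts the perfectoid Riemann extension theorem of Scholze \cite{Sch15} and Andr\'e \cite{An18}, in the quantitative form found by Bhatt \cite{Bh18}. Its closest predecessor is the theorem of Bhatt and Scholze that an integral algebra over a perfectoid ring has a perfectoid hull \cite[Theorem 10.11]{BS22}. Hansen and Johansson \cite{HJ23} use that theorem to transport perfectoidness from one Shimura variety to another. Theorem \ref{thm:glue} needs no perfectoid base ring, which is why it applies when no such comparison is available.

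\end{document}
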